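\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ab}{\mathbf A}
\newcommand{\Bb}{\mathbf B}
\newcommand{\Hb}{\mathbf H}
\newcommand{\Jb}{\mathbf J}
\newcommand{\Mb}{\mathbf M}
\newcommand{\Wb}{\mathbf W}
\newcommand{\ab}{\mathbf a}
\newcommand{\Nd}{\mathsf N}
\newcommand{\dd}{\mathrm d}
\newcommand{\df}{\mathfrak d}
\newcommand{\Egs}{\mathrm E_{\rm gs}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Kin}{Kin}
\DeclareMathOperator{\Imag}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

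\title[The intermediate state in three dimensions]{The ground state energy of a three dimensional type~I superconductor in the intermediate state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Ginzburg-Landau functional of a large type~I superconductor when the normal and superconducting phases each fill a fixed fraction of the sample. For every $\kappa<1/\sqrt2$, every ellipsoid of size $R$ and every applied field in the intermediate range, we prove that the ground state energy equals the classical bulk term plus $cR^{7/3}+o(R^{7/3})$. The coefficient $c$ is the product of a geometric integral, a power of the one dimensional wall energy, and a universal function of the volume fraction defined by a thermodynamic limit. This establishes Landau's branching law with a sharp constant. We obtain the corresponding formula for plates, and show that minimizers spend two thirds of the excess energy on walls and one third on bending the field.
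\end{abstract}

\maketitle

\section{Introduction and main results}

A type~I superconductor has two ways of responding to a magnetic field. It can expel the field, or it can give up superconductivity and let the field through. For a long cylinder parallel to the field, the change takes place at a single intensity, the thermodynamic critical field. For a sample such as a ball there is instead a range of intensities in which superconducting and normal domains coexist. This is the \emph{intermediate state}, whose averaged description goes back to Peierls and London, see \cite{LL}. Landau \cite{La} predicted that the normal domains branch as they approach the surface. Assuming a laminar geometry, he found that the domain structure of a plate costs an energy per unit area proportional to the cube root of the thickness.

The rigorous theory has been developed for periodic plates. For a sharp interface model, the order of magnitude of the minimal energy was determined in \cite{CKO,CCKO}. Conti, Otto and Serfaty \cite{COS} obtained the order of magnitude for the Ginzburg-Landau functional, when the Ginzburg-Landau parameter $\kappa$ is at most $1/2$ and the applied field is a small fraction of the critical one. Conti, Goldman, Otto and Serfaty \cite{CGOS} went beyond the order of magnitude and derived a branched transport problem as a $\Gamma$-limit. In their regime, both $\kappa$ and the volume fraction of the normal phase tend to zero. The case where neither vanishes was taken up by Cosenza, Goldman and Zilio \cite{CGZ}, who proved $\Gamma$-convergence to the perimeter in two dimensions, where there is no branching. In three dimensions this case has remained open. For a bounded sample we are not aware of an earlier proof even of the order of magnitude. In this paper we determine the asymptotics at fixed $\kappa$ and fixed volume fraction, for ellipsoids and for plates.

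Fix $\kappa\in(0,1/\sqrt2)$ and put
\[
h=\kappa/\sqrt2\in(0,1/2)\,.
\]
When lengths are measured in units of the penetration depth, $h$ is the thermodynamic critical field. Let $\Omega_1\subset\R^3$ be an open solid ellipsoid, let $\Omega=R\,\Omega_1$, and let $\Hb\in\R^3$ be the applied field. The energy is
\begin{equation}\label{eq-GL}
\mathcal E(\psi,\Ab)=\int_\Omega\Big(|(\nabla-i\Ab)\psi|^2+h^2(1-|\psi|^2)^2\Big)dx+\int_{\R^3}|\curl\Ab-\Hb|^2\,dx\,.
\end{equation}
A pair is admissible if $\psi\in H^1(\Omega;\C)$, $\Div\Ab=0$ and $\Ab-\frac12\Hb\times x\in\dot H^1(\R^3)$. We denote by $\Egs(R)$ the infimum of $\mathcal E$ over admissible pairs.

To describe the intermediate range we recall a classical property of ellipsoids \cite{LL}. For $\Mb\in\R^3$, let $U_\Mb$ solve $\Delta U_\Mb=\Div(\Mb\mathbf 1_{\Omega_1})$ with $\nabla U_\Mb\in L^2(\R^3)$. Then $\nabla U_\Mb$ is bounded, and $\nabla U_\Mb=\Nd\Mb$ in $\Omega_1$. The demagnetizing matrix $\Nd$ is symmetric, positive definite and of trace one. We assume that
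\begin{equation}\label{eq-range}
|\Hb|<h<|(I-\Nd)^{-1}\Hb|\,.
\end{equation}
The norm of $(I-(1-\theta)\Nd)^{-1}\Hb$ is strictly decreasing in $\theta$, so it equals $h$ for exactly one $\theta\in(0,1)$. We rotate the coordinates so that
\begin{equation}\label{eq-theta}
\Hb=h\big(I-(1-\theta)\Nd\big)e_3\,.
\end{equation}
Physically, $\theta$ is the volume fraction of the normal phase and $e_3$ is the direction of the domains. A prime on a vector will denote its first two, or horizontal, components.

The statements involve the following quantities.
\begin{itemize}
\item $\omega\subset\R^2$ is the projection of $\Omega_1$ along $e_3$, and $2T(x')$ is the length of the vertical chord of $\Omega_1$ over $x'\in\omega$.
\item $\sigma=\sigma(\kappa)>0$ is the energy of the one dimensional wall between the two phases. It is defined in Section~\ref{sec-wall}, together with a nondecreasing function $G$ on $[0,1]$ with $G(0)=0$ and $G(1)=\sigma$.
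\item $E(\theta)\in(0,\infty)$ is the thermodynamic limit constructed in Section~\ref{sec-red}. It depends on $\theta$ only.
\end{itemize}
For an open set $D\subset\omega$ we put
\begin{equation}\label{eq-Lambda}
\Lambda(D)=2E(\theta)\,(\sigma h)^{2/3}\int_DT(x')^{1/3}\,dx'\,,\qquad \Omega_D=\{x\in\Omega:x'/R\in D\}\,.
\end{equation}

\begin{thm}\label{thm-main}
Let $0<\kappa<1/\sqrt2$ and assume \eqref{eq-range}. Then, as $R\to\infty$,
\[
\Egs(R)=h^2\big(1-(1-\theta)^2\Nd_{33}\big)|\Omega_1|\,R^3+\Lambda(\omega)\,R^{7/3}+o(R^{7/3})\,.
\]
\end{thm}

The second theorem describes where the energy is located and what it is spent on. It applies in particular to minimizers. Since $G(|\psi|)/\sigma$ is close to the indicator function of the superconducting phase, the first integral below represents $\sigma$ times the area of the walls.

\begin{thm}\label{thm-distr}
Under the same assumptions, let $(\psi,\Ab)$ be a family of admissible pairs with $|\psi|\le1$ and $\mathcal E(\psi,\Ab)=\Egs(R)+o(R^{7/3})$. If $D\subset\omega$ is open and $|\partial D|=0$, then
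\[
R^{-7/3}\int_{\Omega_D}|\nabla'G(|\psi|)|\,dx\to\frac23\Lambda(D)\,,\qquad
R^{-7/3}\int_{\Omega_D}|(\curl\Ab)'|^2\,dx\to\frac13\Lambda(D)\,.
\]
\end{thm}

The third theorem is set in the geometry of \cite{COS,CGOS}. Here $\Omega=(\R/L\Z)^2\times(-R,R)$, the last integral in \eqref{eq-GL} is over $(\R/L\Z)^2\times\R$, and $\Hb=\theta he_3$. The admissible pairs are those in $H^1_{\rm loc}$ that are gauge equivalent to their translates by $L\Z^2\times\{0\}$.

\begin{thm}\label{thm-plate}
Let $0<\kappa<1/\sqrt2$ and $0<\theta<1$. If $R\to\infty$ and $L/R^{2/3}\to\infty$, with $\theta hL^2\in2\pi\Z$, then the ground state energy of the plate is
\[
h^2\theta(2-\theta)|\Omega|+\big(2E(\theta)(\sigma h)^{2/3}+o(1)\big)L^2R^{1/3}\,.
\]
\end{thm}

\begin{rem}
For the unit ball, $\Nd=I/3$. Condition \eqref{eq-range} reads $2h/3<|\Hb|<h$, and
\[
\theta=\frac{3|\Hb|}h-2\,,\qquad \Lambda(\omega)=\frac{12\pi}7E(\theta)(\sigma h)^{2/3}\,.
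\]
We do not compute $E(\theta)$ in closed form, and we do not claim uniformity as $\theta$ tends to $0$ or $1$.
\end{rem}

The plan of the proof comes from the work of Fournais, Kachmar and Persson \cite{FKP} on type~II superconductors near the second critical field. They attach cylinders with a large square base to the boundary, and obtain an energy per unit area as a thermodynamic limit in the size of the base. The same cylinders then serve to cut up a minimizer and to assemble a trial state. In the intermediate state the microstructure fills the sample. However, its horizontal scale $R^{2/3}$ is much smaller than $R$, so the cylinders still decouple if they are continued along the field to the middle of the sample. For uniaxial ferromagnets, a sharp constant was obtained from a $\Gamma$-limit and a thermodynamic limit by Otto and Viehmann \cite{OV}. That model has neither a Meissner constraint nor flux quantization.

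These two features account for most of the work below. Flux cannot be removed with a cut-off function, so in the thermodynamic limit we store it in reservoirs outside the cylinder. The upper bound of \cite{CGOS} rests on approximation by regular trees, for which we have no substitute at positive volume fraction. We start instead from an arbitrary pattern of finite energy. We insert walls wherever it is flat, in the spirit of the blow-up method \cite{FM}, and then quantize all fluxes at once by rounding a network flow. Finally, the constant in \cite{CGZ} is defined by a cell problem, whose optimal profile is conjectured there to be one dimensional. We work with the one dimensional constant directly, through a calibration inequality (Lemma~\ref{lem-apriori}). It combines the Bogomol'nyi identity, as used in \cite{COS}, with the Modica-Mortola argument \cite{Mo}.

\section{The wall constant $\sigma$}\label{sec-wall}

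Chapman, Howison, McLeod and Ockendon \cite{CHMO} proved that the system
\begin{equation}\label{eq-ode}
f''=fq^2-2h^2f(1-f^2)\,,\qquad q''=f^2q\qquad\text{on }\R
\end{equation}
has a solution $(f_0,q_0)$ with $f_0$ decreasing, $0<f_0<1$, $q_0>0$, and
\[
(f_0,q_0)\to(1,0)\ \text{ at }-\infty\,,\qquad (f_0,q_0')\to(0,h)\ \text{ at }+\infty\,.
\]
Their second unknown is $q_0/\kappa$. On functions of one variable, a prime denotes the derivative. By convexity of $q_0$ we have $0<q_0'<h$. The first integral of \eqref{eq-ode}, evaluated at $-\infty$, gives
\begin{equation}\label{eq-first}
f_0'^2-f_0^2q_0^2=h^2(1-f_0^2)^2-q_0'^2\,.
\end{equation}

\begin{lem}\label{lem-profile}
We have $0<f_0q_0\le-f_0'$ on $\R$.
\end{lem}

\begin{proof}
The function $u=h(1-f_0^2)-q_0'$ tends to $0$ at both ends. Suppose that it has a negative minimum. There $u'=0$ gives $f_0q_0=-2hf_0'$. Since $2h<1$, the left side of \eqref{eq-first} is nonnegative at that point. Hence so is $u$, a contradiction. Thus $u\ge0$, and the claim follows from \eqref{eq-first}.
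\end{proof}

The lemma shows that $f_0$ has Gaussian decay at $+\infty$. By the second equation, $q_0(s)-hs$ converges exponentially fast as $s\to+\infty$. We translate so that the limit is $0$. At $-\infty$, the functions $q_0$ and $q_0'$ decay exponentially. By \eqref{eq-first}, $f_0'$ is bounded, hence square integrable, and $1-f_0\in L^2(-\infty,0)$. Define
\begin{equation}\label{eq-w}
\mathfrak w(f,q)=f'^2+f^2q^2+4hff'q+\big(q'-h(1-f^2)\big)^2\,,\qquad \sigma=\int_\R\mathfrak w(f_0,q_0)\,ds\,.
\end{equation}
Since $2h<1$, we have $\mathfrak w\ge0$ and $0<\sigma<\infty$. The density $\mathfrak w$ differs from the classical one,
\[
f'^2+f^2q^2+h^2(1-f^2)^2+q'^2-2hq'\,,
\]
by the derivative $2h(f^2q)'$. By \eqref{eq-first}, the classical density of $(f_0,q_0)$ equals $2f_0'^2+2q_0'(q_0'-h)$. An integration by parts therefore gives $\sigma=2\int_\R(f_0'^2-f_0^2q_0^2)\,ds$.

We define continuous functions $P$ and $G$ on $[0,1]$ by
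\[
P\big(f_0(s)^2\big)=h-q_0'(s)\,,\qquad G\big(f_0(s)\big)=2\int_s^\infty(f_0'^2-f_0^2q_0^2)\,.
\]
They are $C^1$ on $(0,1)$, and $P(0)=G(0)=0$, $P(1)=h$, $G(1)=\sigma$. Differentiation gives $P'(f_0^2)=f_0q_0/(2|f_0'|)$. By Lemma~\ref{lem-profile} and \eqref{eq-first}, for $0<r<1$,
\begin{equation}\label{eq-PG}
0<P'\le\tfrac12\,,\qquad G'(r)=2\sqrt{1-4P'(r^2)^2}\,\sqrt{h^2(1-r^2)^2-\big(h-P(r^2)\big)^2}\,.
\end{equation}
Both radicands are nonnegative, and $G$ is Lipschitz.

For the upper bound we need walls of finite width. Cutting off the tails of $(f_0,q_0)$, we obtain for each $b\ge1$ a smooth pair $(f_b,q_b)$ with $0\le f_b\le1$ and
\begin{equation}\label{eq-trunc}
(f_b,q_b)=\begin{cases}(1,0)&\text{for }s\le-b,\\(0,hs)&\text{for }s\ge b,\end{cases}
\qquad \sigma_b:=\int_\R\mathfrak w(f_b,q_b)\,ds\to\sigma\quad\text{as }b\to\infty\,.
\end{equation}

\section{The reduced energy}\label{sec-red}

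\subsection{Definitions and preliminary properties}

In this section constants depend only on $\theta\in(0,1)$. Let $U\subset\R^2$ be open and let $I$ be a bounded interval. A \emph{pattern} on $U\times I$ is a pair of functions of $(y,t)$, namely $\chi\in L^\infty(U\times I;\{0,1\})$ and $m\in L^2(U\times I;\R^2)$, such that
\begin{equation}\label{eq-cont}
\partial_t\chi+\Div m=0
\end{equation}
in the sense of distributions, and $(1-\chi)m=0$. One should think of $\chi$ as the normal phase, of $m$ as the horizontal field, and of $t$ as the depth below the surface. We put
\[
\Per=\int_I|D\chi(\cdot,t)|(U)\,dt\,,\qquad \Kin=\int_{U\times I}|m|^2\,dy\,dt\,,\qquad\mathcal S(\chi,m)=\Per+\Kin\,.
\]

By \eqref{eq-cont}, $t\mapsto\int\chi\varphi\,dy$ is in $H^1(I)$ for every $\varphi\in C_c^1(U)$. Thus $\chi$ has a trace at each $t\in\overline I$, with values in $[0,1]$, which depends weakly continuously on $t$. Patterns can be reversed in $t$, and two patterns can be joined if their traces agree. Under the dilation
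\begin{equation}\label{eq-scale}
(\chi,m)\mapsto\Big(\chi,\frac\lambda\tau m\Big)\Big(\frac y\lambda,\frac t\tau\Big)\,,\qquad\text{we have}\qquad \Per\mapsto\lambda\tau\Per\,,\quad\Kin\mapsto\frac{\lambda^4}\tau\Kin\,.
\end{equation}

Let $K_\ell=(0,\ell)^2$. We introduce two ground state energies.
\begin{itemize}
\item $e_N(\ell)$ is the infimum of $\mathcal S$ over patterns on $K_\ell\times(0,1)$ with trace $\theta$ at $t=0$.
\item $e_D(\ell)$ is the infimum of $\mathcal S$ over patterns on $\R^2\times(0,1)$ that vanish outside $K_\ell\times(0,1)$ and have trace $\theta\mathbf 1_{K_\ell}$ at $t=0$.
\end{itemize}
In the second problem no flux crosses $\partial K_\ell$, and perimeter on $\partial K_\ell$ is counted. Clearly $e_N\le e_D$. No condition is imposed at $t=1$, which corresponds to the middle of the sample.

\begin{lem}\label{lem-comp}
Let $\chi_n$ and $m_n$ be bounded in $L^2(K_\ell\times I)$ and satisfy \eqref{eq-cont}. Suppose that $\chi_n-g_n\to0$ in $L^1$, where $g_n$ is bounded in $L^1(I;BV(K_\ell))$. Then $(\chi_n)$ is precompact in $L^1(K_\ell\times I)$.
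\end{lem}

\begin{proof}
Let $K'\Subset K_\ell$, and mollify $\chi_n$ in $y$ at a small scale $\varepsilon$. By \eqref{eq-cont}, the mollified sequence is bounded in $H^1(K'\times I)$. Its distance to $\chi_n$ in $L^1(K'\times I)$ is at most $C\varepsilon+o(1)$. This gives compactness in $L^1(K'\times I)$, and the $L^2$ bound controls the rest.
\end{proof}

\subsection{A rough estimate}

The construction in the next lemma is a version of Landau's branched laminate.

\begin{lem}\label{lem-lam}
There is a pattern of finite energy, admissible for $e_D(1)$, whose trace at $t=1$ is the indicator function of $(0,\theta)\times(0,1)$. Moreover, $e_N(1)>0$.
\end{lem}

\begin{proof}
Let $p=2^{-k}$, $k\ge0$. At $t=p^{3/2}$, let the normal set be $\{y\in K_1:y_1\in(0,\theta p)+p\Z\}$. Between $t=(p/2)^{3/2}$ and $t=p^{3/2}$, slide every second strip at constant speed until it touches its left neighbor. Take $m$ to be $\chi$ times the velocity. This step costs at most $C(p^{3/2}p^{-1}+p^2p^{-3/2})$, which is summable over $k$. The trace at $t=0$ is $\theta\mathbf 1_{K_1}$.

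If $e_N(1)=0$, then along a minimizing sequence $m_n\to0$, so $\chi_n\to\theta$ weakly. By Lemma~\ref{lem-comp} the convergence is strong, which is impossible for indicator functions.
\end{proof}

\subsection{The thermodynamic limit}

\begin{thm}\label{thm-tdl}
There is a number $E(\theta)\in(0,\infty)$ such that
\[
E(\theta)=\lim_{\ell\to\infty}\frac{e_N(\ell)}{\ell^2}=\sup_\ell\frac{e_N(\ell)}{\ell^2}=\lim_{\ell\to\infty}\frac{e_D(\ell)}{\ell^2}=\inf_\ell\frac{e_D(\ell)}{\ell^2}\,.
\]
\end{thm}

\begin{proof}
Restriction to subsquares gives $e_N(\ell')\ge\lfloor\ell'/\ell\rfloor^2e_N(\ell)$. Hence $e_N(\ell)/\ell^2$ converges to its supremum, which we call $E$. Tiling and \eqref{eq-scale} give $e_D(\lambda n\ell)\le\lambda^4n^2e_D(\ell)$ for $n\in\mathbb N$ and $\lambda\ge1$. Hence $e_D(\ell)/\ell^2$ converges to its infimum $E'$. By Lemma~\ref{lem-lam}, $0<E\le E'<\infty$. It remains to prove $E'\le E$.

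Fix $\delta\in(0,1/2)$ and $\tau=k^{-3/2}$, where $k\ge2$ is an integer. For large $\ell_0$, take a pattern $(\chi,m)$ admissible for $e_N(\ell_0)$, with energy at most $E\ell_0^2+1$.

\medskip
\emph{Step 1: Choice of a cut.} Let $\ell=\lfloor(1-\delta)\ell_0\rfloor$ and $K=(a,a+\ell)^2$, where $0<a<\delta\ell_0$. For almost every $a$, the outward normal component $g$ of $m$ on $\partial K$ satisfies
\[
\partial_t(\chi\mathbf 1_K)+\Div(m\mathbf 1_K)=-g\,\mathcal H^1|_{\partial K}\,.
\]
By Fubini's theorem, we can choose such an $a$ with $\|g\|^2_{L^2(\partial K\times(0,1))}\le C\ell_0/\delta$. Divide $\partial K$ into $4\ell$ unit segments $I_j$, and put
\[
\gamma_j=\|g\|_{L^2(I_j\times(0,1))}\,,\qquad d_j=\Big\lceil\frac{1+\gamma_j}{\min(\theta,1-\theta)}\Big\rceil\,.
\]
Then
\begin{equation}\label{eq-dj}
\max_jd_j\le C(\ell_0/\delta)^{1/2}\,,\qquad\sum_jd_j^3\le C(\ell_0/\delta)^{3/2}\,.
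\end{equation}

\emph{Step 2: Reservoirs.} Attach to $I_j$, outside $K$, the rectangle $(0,d_j)\times I_j$, where the first coordinate is the distance to $I_j$. These rectangles are disjoint. For $0<t<1$, let the normal set in the rectangle be $(0,\lambda_j(t))\times I_j$, where
\[
\lambda_j(t)=\theta d_j+\int_0^t\bar g_j\,,\qquad\bar g_j(t)=\int_{I_j}g(\cdot,t)\,.
\]
The choice of $d_j$ ensures that $1\le\lambda_j\le d_j-1$.

On $(0,1)\times I_j$, let $m$ be the gradient of the harmonic function with inflow $g$ through $I_j$, constant outflow $\bar g_j$ through the opposite side, and no flux through the other sides. By the trace inequality, the $L^2$ norm of this gradient is at most $C\|g(\cdot,t)\|_{L^2(I_j)}$. On $(1,\lambda_j(t))\times I_j$, let $m$ be $\bar g_j(t)$ times the outward normal of $K$.

Together with the restriction of $(\chi,m)$ to $K$, this defines a pattern on $\R^2\times(0,1)$. Its energy is at most $E\ell_0^2+1+4\ell+C\sum_jd_j^3$.

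\medskip
\emph{Step 3: Preparation of the reservoirs.} We extend this pattern to $-\tau<t<0$, so that it starts from the constant $\theta$.

In each unit square of the $j$-th rectangle, use the laminate of Lemma~\ref{lem-lam} on $(-\tau,-\tau/2)$, oriented so that it ends with the strip $(n,n+\theta)\times I_j$. On $(-\tau/2,0)$, slide this strip at constant speed to $(\theta n,\theta n+\theta)\times I_j$. The strips do not overlap, and their union at $t=0$ is $(0,\theta d_j)\times I_j$. The cost is at most $Cd_j^3/\tau$.

Divide $K$ into squares of side $1/k$. In each of them use the laminate on $(-\tau,-\tau/2)$ and its reversal on $(-\tau/2,0)$. The trace is $\theta$ at both ends. By \eqref{eq-scale}, the total cost is at most $C\tau^{1/3}\ell^2$.

\medskip
\emph{Step 4: Conclusion.} The square concentric with $K$ and of side $\ell_1=\ell+2\max_jd_j$ contains all the rectangles. Fill each of its unused unit squares with the laminate on $(-\tau,1-\tau)$. Restrict the whole pattern to this interval and translate. By \eqref{eq-dj},
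\[
E'\ell^2\le e_D(\ell_1)\le E\ell_0^2+1+C\tau^{1/3}\ell_0^2+C\tau^{-1}(\ell_0/\delta)^{3/2}\,.
\]
Divide by $\ell_0^2$ and let $\ell_0\to\infty$. Then let $\tau\to0$ and $\delta\to0$.
\end{proof}

\section{Auxiliary results}

From now on, constants may depend on $\kappa$, $\Hb$ and $\Omega_1$, but not on $R$.

\subsection{Separation of the bulk term}

Put $\Mb=-(1-\theta)he_3$, $U(x)=RU_\Mb(x/R)$ and
\[
\Bb_*=\Hb-\nabla U+\Mb\mathbf 1_\Omega\,.
\]
This field is divergence free, bounded uniformly in $R$, and harmonic outside $\overline\Omega$. By \eqref{eq-theta}, we have $\Hb-\nabla U=he_3$ and $\Bb_*=\theta he_3$ in $\Omega$.

For an admissible pair we write
\[
\Bb=\curl\Ab\,,\qquad p=(\nabla-i\Ab)\psi\,,\qquad\rho=|\psi|^2\,.
\]
The field $\Bb-\Hb$ is orthogonal to $\nabla U$ in $L^2(\R^3)$, and $\|\nabla U\|_2^2=|\Omega|\,\Mb\cdot\Nd\Mb$. Therefore $\|\Bb-\Hb\|_2^2=\|\Bb-\Hb+\nabla U\|_2^2-|\Omega|\,\Mb\cdot\Nd\Mb$. It follows that
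\begin{equation}\label{eq-split}
\mathcal E(\psi,\Ab)=h^2\big(1-(1-\theta)^2\Nd_{33}\big)|\Omega|+\mathcal F(\psi,\Ab)\,,
\end{equation}
where
\begin{equation}\label{eq-F}
\mathcal F(\psi,\Ab)=\int_\Omega\Big(|p|^2+h^2(1-\rho)^2+|\Bb|^2-2hB_3\Big)dx+\int_{\Omega^c}|\Bb-\Bb_*|^2\,dx\,.
\end{equation}
Replacing $\psi$ by $\psi/\max(1,|\psi|)$ does not increase the energy, so we only consider $|\psi|\le1$.

\subsection{A priori estimates and calibration}

Let $j=\Imag(\overline\psi p)$. Let $\Wb$ be the vector with $W_3=2\Imag(\overline{p_1}p_2)$, the other components being obtained by cyclic permutation. A direct computation gives
\begin{equation}\label{eq-bog}
\curl j=\Wb-\rho\Bb\,,\qquad\nabla\rho\times j=\rho\Wb\,.
\end{equation}
Consequently, for every polynomial $\Phi$ with $\Phi(0)=0$,
\begin{equation}\label{eq-Phi}
\curl\Big(\frac{\Phi(\rho)}\rho\,j\Big)=\Phi'(\rho)\Wb-\Phi(\rho)\Bb
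\end{equation}
in the sense of distributions. Note that $\Wb=0$ almost everywhere on $\{\rho\in\{0,1\}\}$. By dominated convergence, \eqref{eq-Phi} thus extends to Lipschitz functions $\Phi$ that vanish at $0$ and are $C^1$ on $(0,1)$. Where $r=|\psi|>0$, we have
\begin{equation}\label{eq-point}
|p'|^2=|\nabla'r|^2+\frac{|j'|^2}{r^2}\,,\qquad|W_3|\le2|\nabla'r|\frac{|j'|}r\le|p'|^2\,.
\end{equation}
We also need the nonnegative density
\[
\mathfrak n=\mathbf 1_\Omega\Big(|p|^2+|\Bb-h(1-\rho)e_3|^2+\rho(1-\rho)^2\Big)+\mathbf 1_{\Omega^c}|\Bb-\Bb_*|^2\,.
\]

\begin{lem}\label{lem-apriori}
Suppose that $|\psi|\le1$ and $\mathcal F(\psi,\Ab)\le CR^{7/3}$. Then $\int_{\R^3}\mathfrak n\,dx=O(R^{7/3})$ and
\begin{equation}\label{eq-calib}
\mathcal F(\psi,\Ab)\ge\int_\Omega\Big(|\nabla'G(|\psi|)|+|\Bb'|^2\Big)dx-O(R^{13/6})\,.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal N$ be the integral of $\mathfrak n$ with the term $\rho(1-\rho)^2$ omitted. Let $\zeta=\min(1,\dist(\cdot,\Omega^c))$. The set $\Omega\cap\{\zeta<1\}$ has volume $O(R^2)$. Testing \eqref{eq-Phi} with $\zeta e_3$ gives
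\begin{equation}\label{eq-test}
\Big|\int_\Omega\Phi(\rho)B_3-\int_\Omega\zeta\Phi'(\rho)W_3\Big|\le C_\Phi\int_{\Omega\cap\{\zeta<1\}}(|p|+|B_3|)\le C_\Phi\big(R^2+R\mathcal N^{1/2}\big)\,.
\end{equation}
We use this with three choices of $\Phi$.

First, $\mathcal F=\mathcal N-2h\int_\Omega\rho B_3$. Taking $\Phi(\rho)=\rho$ and using \eqref{eq-point}, we get
\[
\mathcal F\ge(1-2h)\mathcal N-C(R^2+R\mathcal N^{1/2})\,.
\]
Thus $\mathcal N=O(R^{7/3})$, and the right side of \eqref{eq-test} is $O(R^{13/6})$.

Second, for $\Phi(\rho)=\rho(1-\rho)$ we have
\[
h\int_\Omega\rho(1-\rho)^2=\int_\Omega\Phi B_3-\int_\Omega\Phi\,\big(B_3-h(1-\rho)\big)\le CR^{7/3}+\mathcal N^{1/2}\Big(\int_\Omega\rho(1-\rho)^2\Big)^{1/2}.
\]
This completes the estimate of $\int\mathfrak n$.

Third, take $\Phi=P$. We have $B_3^2-2hB_3\ge-(h-P(\rho))^2-2P(\rho)B_3$. Moreover, by \eqref{eq-point},
\[
|p'|^2-2\zeta P'(\rho)W_3\ge\big(1-4P'(\rho)^2\big)|\nabla'r|^2\,.
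\]
Hence, up to the error in \eqref{eq-test}, $\mathcal F$ is at least the integral over $\Omega$ of
\[
\big(1-4P'(\rho)^2\big)|\nabla'r|^2+h^2(1-\rho)^2-\big(h-P(\rho)\big)^2+|\Bb'|^2\,.
\]
By \eqref{eq-PG}, this is at least $G'(r)|\nabla'r|+|\Bb'|^2$. On $\{r\in\{0,1\}\}$ both expressions reduce to $|\Bb'|^2$ almost everywhere.
\end{proof}

\subsection{Flux quantization}

A \emph{cell} is a closed unit cube with vertices in $\Z^3$. Given a compact set $Z$, let $\mathcal C$ be the set of cells that meet $Z$. A cell is \emph{near $Z$} if it meets a cell of $\mathcal C$. An edge is \emph{active} if it belongs to a cell of $\mathcal C$. A face is \emph{mixed} if it has both active and inactive edges.

\begin{lem}\label{lem-quant}
Let $\Jb$ be a smooth divergence free field on $\R^3$. Suppose that $\Jb$ vanishes on finitely many disjoint, bounded, open, convex sets $Y_i$. Put
\[
\Delta=\#\{\text{mixed faces contained in no }Y_i\}+\sum_{c\text{ near }Z}\Big(\|\Jb\|_{L^\infty(c)}+\|\Jb\|^2_{L^\infty(c)}\Big)\,.
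\]
Then there are a field $\Ab_1\in L^\infty_{\rm loc}$ and a continuous, piecewise smooth function $v$ on $\bigcup\mathcal C$, with $|v|\le1$, such that
\[
\int_{\R^3}|\curl\Ab_1-\Jb|^2+\int_{\bigcup\mathcal C}\Big(|(\nabla-i\Ab_1)v|^2+(1-|v|)^2\Big)\le C\Delta\,.
\]
The constant $C$ is universal.
\end{lem}

\begin{proof}
We use cochains on the cubic lattice, with coboundary $\dd$.

\medskip
\emph{Step 1: Choice of gauge.} Let $\Ab_0$ be a smooth potential of $\Jb$, and let $\alpha_e=\int_e\Ab_0$ for each oriented edge $e$. On $Y_i$ we have $\Ab_0=\nabla\vartheta_i$. Subtract from $\Ab_0$ the gradient of a smooth function that agrees with $\vartheta_i$ at the lattice points of $Y_i$, for every $i$. Then $\alpha_e=0$ whenever $e\subset Y_i$.

Let $\alpha^1$ equal $\alpha$ on active edges and $0$ on the others, and put $\phi=\dd\alpha^1$. On a face $F$ with no active edge, or contained in some $Y_i$, we have $\phi_F=0$. On a face with four active edges, $\phi_F$ is the flux of $\Jb$. Therefore
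\[
\sum_F\dist(\phi_F,2\pi\Z)\le C\Delta\,.
\]

\emph{Step 2: Rounding.} Since $\dd\phi=0$, the cochain $\phi$ is a finitely supported circulation on the dual graph. Consider the polytope of circulations $z$ with
\[
2\pi\lfloor\phi_F/2\pi\rfloor\le z_F\le2\pi\lceil\phi_F/2\pi\rceil\quad\text{for all }F\,.
\]
The incidence matrix of a directed graph is totally unimodular, so the vertices of this polytope have entries in $2\pi\Z$ \cite[Chapter~19]{Sch}. Write $\phi$ as a convex combination of vertices. If $x$ is the fractional part of $\phi_F/2\pi$, the corresponding average of $|z_F-\phi_F|$ is $4\pi x(1-x)\le2\dist(\phi_F,2\pi\Z)$. Thus some vertex $z$ satisfies
\begin{equation}\label{eq-round}
\sum_F|z_F-\phi_F|^2\le2\pi\sum_F|z_F-\phi_F|\le C\Delta\,.
\end{equation}
Since $\dd z=0$, we have $z=\dd\nu$ for a $1$-cochain $\nu$ with values in $2\pi\Z$.

\medskip
\emph{Step 3: The potential.} Let $\mathcal I$ be the cubical Whitney interpolation. It is linear, and it maps the edge $[0,e_1]$ to the field
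\[
\mathbf 1_{(0,1)}(x_1)\,(1-|x_2|)_+(1-|x_3|)_+\,e_1\,,
\]
and similarly for the other edges. For a cochain $\beta$, the field $\mathcal I\beta$ is polynomial in each cell, has continuous tangential components, and has line integrals $\beta_e$. In a cell, $|\curl\mathcal I\beta|$ is at most $C$ times the largest value of $|\dd\beta|$ on its faces. Put
\[
\Ab_1=\Ab_0+\mathcal I(\nu-\alpha^1)\,.
\]
By \eqref{eq-round}, $\|\curl\Ab_1-\Jb\|_2^2\le C\Delta$. On every active edge, $\int_e\Ab_1=\nu_e\in2\pi\Z$.

\medskip
\emph{Step 4: The phase.} In a cell $c\in\mathcal C$ define
\[
v=\sum_a\lambda_av_a\,,\qquad v_a(x)=\exp\Big(i\int_{[a,x]}\Ab_1\Big)\,.
\]
Here $a$ runs over the vertices of $c$, and the $\lambda_a$ form the trilinear partition of unity. Then $|v|\le1$. On a face, only the vertices of that face contribute, so $v$ is continuous.

Let $\epsilon_c=\|\curl\Ab_1\|_{L^\infty(c)}$. Stokes' theorem gives $|(\nabla-i\Ab_1)v_a|\le C\epsilon_c$. Since all edge integrals lie in $2\pi\Z$, it also gives $|v_a-v_{a'}|\le C\epsilon_c$ for any two vertices. As $\sum_a\nabla\lambda_a=0$, it follows that
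\[
|(\nabla-i\Ab_1)v|+1-|v|\le C\epsilon_c\quad\text{in }c\,.
\]
Finally, $\sum_{c\in\mathcal C}\epsilon_c^2\le C\Delta$ by \eqref{eq-round}.
\end{proof}

\section{Lower bound}\label{sec-lb}

The weight $\alpha$ in the next theorem is needed for Theorem~\ref{thm-distr}.

\begin{thm}\label{thm-lb}
Consider a sequence $R\to\infty$ and admissible pairs with $|\psi|\le1$ and $\mathcal F(\psi,\Ab)\le CR^{7/3}$. For every open set $D\subset\omega$ and every $\alpha>0$,
\[
\liminf_{R\to\infty}R^{-7/3}\int_{\Omega_D}\Big(\alpha|\nabla'G(|\psi|)|+|\Bb'|^2\Big)dx\ge\alpha^{2/3}\Lambda(D)\,.
\]
\end{thm}

\subsection{Decomposition of the energy}

Fix $\ell>0$ and $\varepsilon>0$. Put $w=R^{2/3}$ and
\[
\mathfrak e=\mathbf 1_{\Omega_D}\big(\alpha|\nabla'G(|\psi|)|+|\Bb'|^2\big)+\varepsilon\mathfrak n\,,\qquad
I_R(a)=\frac1{w^2R^{1/3}}\int_{(Ra+wK_\ell)\times\R}\mathfrak e\,dx\,.
\]
By Fubini's theorem,
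\begin{equation}\label{eq-fubini}
\int_DI_R(a)\,da\le\ell^2R^{-7/3}\int_{\R^3}\mathfrak e\,dx\,.
\end{equation}
We will prove that for every $a\in D$, with $T=T(a)$ and $\lambda=(\alpha\sigma T^2/h^2)^{1/3}$,
\begin{equation}\label{eq-column}
\liminf_{R\to\infty}I_R(a)\ge2\ell^2(\alpha\sigma h)^{2/3}T^{1/3}\,\frac{e_N(\ell/\lambda)}{(\ell/\lambda)^2}\,.
\end{equation}
Theorem~\ref{thm-lb} then follows. Indeed, apply Fatou's lemma in \eqref{eq-fubini}, let $\varepsilon\to0$ using Lemma~\ref{lem-apriori}, and let $\ell\to\infty$ using Theorem~\ref{thm-tdl}.

\subsection{The energy in one cylinder}

We may pass to a subsequence along which $I_R(a)$ converges to its lower limit, and assume that this limit is finite. Let $(z-T,z+T)$ be the chord of $\Omega_1$ over $a$. In the lower half of the cylinder we use the variables
\[
x=\big(Ra+wy,\;R(z-T+t)\big)\,,\qquad(y,t)\in K_\ell\times(-1,T)\,.
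\]
Since $w/R\to0$, for each $\delta>0$ and large $R$ the part $t>\delta$ lies in $\Omega_D$, and the part $t<-\delta$ lies outside $\Omega$. The bound on $I_R(a)$ gives
\begin{equation}\label{eq-small}
\int\mathfrak n\,dy\,dt=O(R^{-2/3})\,.
\end{equation}
Put
\[
\widetilde\chi_R=\frac{(\Bb-\Bb_*)_3}h\,,\qquad m_R=\frac R{hw}(\Bb-\Bb_*)'\,.
\]
These functions satisfy \eqref{eq-cont}, and they are bounded in $L^2$ by \eqref{eq-small}. On $\{t>\delta\}$, the contribution of the first term of $\mathfrak e$ to $I_R(a)$ is exactly
\begin{equation}\label{eq-resc}
\int\Big(\alpha|\nabla_yG(|\psi|)|+h^2|m_R|^2\Big)dy\,dt\,.
\end{equation}

On $\{t>\delta\}$, \eqref{eq-small} shows that $\widetilde\chi_R+\theta-(1-\rho)$ and $\rho(1-\rho)$ tend to $0$ in $L^2$. Consequently $G(|\psi|)/\sigma-\rho\to0$ in $L^1$. Lemma~\ref{lem-comp} applies. Along a subsequence, $1-\rho$ and $1-G(|\psi|)/\sigma$ converge strongly on $K_\ell\times(0,T)$ to a function $\chi$ with values in $\{0,1\}$. We may also assume that $m_R$ converges weakly to some $m$.

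On $\{t<-\delta\}$ we have $\widetilde\chi_R\to0$. The weak limit of $\widetilde\chi_R$ is therefore $(\chi-\theta)\mathbf 1_{\{t>0\}}$. It satisfies \eqref{eq-cont} across $t=0$, so $\chi$ has trace $\theta$ at $t=0$.

Next, let $\varphi\in C_c^\infty(K_\ell\times(0,T))$. We have $|\nabla_x\varphi|\le C/w$, $|\Wb|\le C|p|^2$ and $|j|\le|p|$. By \eqref{eq-bog} and \eqref{eq-small},
\[
\Big|\int\rho\,m_R\,\varphi\,dy\,dt\Big|\le CR^{1/3}\big(R^{-2/3}+w^{-1}R^{-1/3}\big)\to0\,.
\]
Hence $(1-\chi)m=0$, and $(\chi,m)$ is a pattern on $K_\ell\times(0,T)$.

By lower semicontinuity in \eqref{eq-resc}, the lower half of the cylinder contributes at least $\alpha\sigma\Per+h^2\Kin$ in the limit. By \eqref{eq-scale} with $\tau=T$, and by the choice of $\lambda$,
\[
\alpha\sigma\Per+h^2\Kin\ge\alpha\sigma\lambda T\,e_N(\ell/\lambda)\,.
\]
Since $\alpha\sigma T/\lambda=(\alpha\sigma h)^{2/3}T^{1/3}$, this is one half of the right side of \eqref{eq-column}. The upper half of the cylinder is treated in the same way. This proves \eqref{eq-column}. \qed

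\section{Upper bound}\label{sec-ub}

\begin{thm}\label{thm-ub}
We have $\displaystyle\limsup_{R\to\infty}R^{-7/3}\inf\mathcal F\le\Lambda(\omega)$.
\end{thm}

The proof uses four parameters, chosen in this order: a small number $\varepsilon$, a wall width $b\ge100$, a mesh size $M\ge100b$, and a tolerance $\eta$ depending on $M$. Constants $C$ may depend on $\varepsilon$, and constants $C_b$ also on $b$. The symbols $o$ and $O$ refer to $R\to\infty$ with all four parameters fixed.

\subsection{A trial field with sharp interfaces}

By Theorem~\ref{thm-tdl}, there are $\ell$ and a pattern $(\chi_0,m_0)$, admissible for $e_D(\ell)$, with energy at most $(E(\theta)+\varepsilon)\ell^2$. Extend it to $0<t<2$ by reversal at $t=1$. Then tile the plane with its translates by $\ell\Z^2$.

Consider a box with a horizontal square base of side $a$ and with height $2\tau$. Put $w_0=(\sigma\tau^2/h^2)^{1/3}$, and suppose that $a\ge\ell w_0$. Let $n=\lfloor a/(\ell w_0)\rfloor$ and $w=a/(n\ell)$, so that $w_0\le w\le2w_0$. With the origin at a lower corner of the box, we define in the box
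\begin{equation}\label{eq-box}
\chi(x)=\chi_0\Big(\frac{x'}w,\frac{x_3}\tau\Big)\,,\qquad\Bb_0(x)=h\Big(\frac w\tau m_0,\chi_0\Big)\Big(\frac{x'}w,\frac{x_3}\tau\Big)\,.
\end{equation}
The field $\Bb_0-\theta he_3$, extended by zero, is divergence free in $\R^3$. Extend $\chi$ by zero as well, and let $|D'\chi|$ be the total variation measure of its horizontal gradient. By \eqref{eq-scale},
\begin{equation}\label{eq-boxenergy}
\sigma|D'\chi|(\R^3)+\int_{\rm box}|\Bb_0'|^2\le2\Big(\frac w{w_0}\Big)^2(E(\theta)+\varepsilon)(\sigma h)^{2/3}a^2\tau^{1/3}\,.
\end{equation}

We now divide $\Omega_1$ into boxes. For a small dyadic number $\delta$, take the closed dyadic cubes of side $\delta$ contained in $\Omega_1$. By convexity, those lying over a given square form a single box. Cover the rest of $\Omega_1$ by the maximal closed dyadic cubes of smaller side contained in $\Omega_1$. A maximal cube of side $s$ lies within distance $Cs$ of $\partial\Omega_1$, so there are at most $Cs^{-2}$ such cubes. Thus, for small $\delta$, we obtain boxes $X_k$, with base sides $a_k$ and heights $2\tau_k$, such that
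\begin{equation}\label{eq-sum}
\sum_ka_k^2\tau_k^{1/3}\le\int_\omega T^{1/3}\,dx'+\varepsilon\,.
\end{equation}

Put $s_0=\ell^3\sigma/h^2$. For large $R$, the construction \eqref{eq-box} applies to every box $RX_k$ with $Ra_k\ge s_0$. Let $V$ be the interior of the union of these boxes. Then $\Omega\setminus V$ lies within a bounded distance of $\partial\Omega$. Define $\chi$ and $\Bb_0$ by \eqref{eq-box} in each box, and put $\chi=0$ and $\Bb_0=\Bb_*$ outside $V$. The field $\Bb_0$ is divergence free, and in $V$ it satisfies
\[
(\Bb_0)_3=h\chi\,,\qquad(1-\chi)\Bb_0'=0\,.
\]
Let $\mu=|D'\chi|$. For each $k$, $w/w_0\to1$ as $R\to\infty$. By \eqref{eq-boxenergy}, \eqref{eq-sum} and dominated convergence,
\begin{equation}\label{eq-sharp}
\limsup_{R\to\infty}R^{-7/3}\Big(\sigma\mu(\R^3)+\int_V|\Bb_0'|^2\Big)\le2(E(\theta)+\varepsilon)(\sigma h)^{2/3}\Big(\int_\omega T^{1/3}+\varepsilon\Big)\,.
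\end{equation}

We discard the null set of heights at which the slice of $(\Bb_0)_3$ differs from its trace. A point $x$ is called \emph{flat} if the following holds in the horizontal disc of radius $10M$ centered at $x$. The slice $\chi(\cdot,x_3)$ has perimeter at most $30M$, and it is within $\eta$ in $L^1$ of the indicator function of a half-plane whose boundary contains $x'$.

\begin{lem}\label{lem-flat}\leavevmode
\begin{enumerate}
\item If $Y\subset V$ and $|Y|=O(R^{7/3})$, then $\int_Y|\Bb_0'|^2=o(R^{7/3})$.
\item The points that are not flat have $\mu$-measure $o(R^{7/3})$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq-boxenergy} and \eqref{eq-sum}, it suffices to consider one box $RX_k$, with $k$ fixed. In this box $w$ is of order $R^{2/3}$. For every $A>0$, the integral in (1) over the box is at most
\[
CA^2R^{-2/3}|Y|+CR^{7/3}\int_{(K_\ell\times(0,1))\cap\{|m_0|>A\}}|m_0|^2\,.
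\]
This proves (1).

For (2), the points within distance $10M$ of the lateral boundary of the box involve only $O(n)$ of its $n^2$ periods, so they can be ignored. At the other points, flatness is a property of a slice of $\chi_0$ at the scale $10M/w$, which tends to zero. By De Giorgi's blow-up theorem \cite[Theorem~3.59]{AFP}, it holds for large $R$ at every point of the reduced boundary of that slice. We conclude by dominated convergence with respect to the fixed measure $|D_y\chi_0|$ on one period.
\end{proof}

\subsection{Good cubes}

Take a grid of open cubes of side $M$. Let $\Gamma$ be the set of points within distance $10b$ of its faces. By averaging over translations of the grid, we can arrange that
\begin{equation}\label{eq-Gamma}
\mu(\Gamma)\le CbM^{-1}R^{7/3}\,.
\end{equation}
We write $kQ$ for the cube concentric with $Q$ and $k$ times as large. A cube $Q$ of the grid is \emph{good} if it contains a flat point, $3Q\subset V$, and $\int_{3Q}|\Bb_0'|^2\le\eta$. The other cubes are \emph{bad}.

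Enumerate the good cubes as $Q_i$, and choose a flat point $x_i\in Q_i$. Let $n_i$ be the horizontal unit vector pointing into the corresponding half-plane. Put
\[
s_i(x)=n_i\cdot(x-x_i)\,,\qquad\chi_i=\mathbf 1_{\{s_i>0\}}\,,\qquad\Pi_i=\{s_i=0\}\,.
\]

\begin{lem}\label{lem-good}
If $\eta$ is small enough, depending on $M$, then the following statements hold.
\begin{enumerate}
\item $\int_{2Q_i}\big(|\chi-\chi_i|+|\Bb_0'|^2\big)\le M^{-10}$.
\item If $Y\subset\Pi_i$ and its open $1$-neighborhood $Y^+$ lies in $2Q_i$, then $\mathcal H^2(Y)\le\mu(Y^+)+M^{-10}$.
\item There are at most $CM^{-2}R^{7/3}$ good cubes.
\item The union of the bad cubes has $\mu$-measure $o(R^{7/3})$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $S$ be the base of $3Q_i$. Choose $\varphi\in C_c^1(S)$ with $|\varphi|\le1$, $|\nabla\varphi|\le C\eta^{-1/4}$ and $\|\varphi-(1-2\chi_i)\|_{L^1(S)}\le CM\eta^{1/4}$. Since $\Div\Bb_0=0$, the integral $\int_S\chi\varphi\,dx'$ varies by at most $CM^{3/2}\eta^{1/4}$ along the height of $3Q_i$. Now use the identity $|\chi-\chi_i|=(1-2\chi_i)(\chi-\chi_i)$ and the flatness of $x_i$. Each slice of $\chi$ in $3Q_i$ is then within $CM^{3/2}\eta^{1/4}$ of $\chi_i$ in $L^1(S)$.

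(2) With $\varphi=(1-\dist(\cdot,Y))_+$, we have
\[
\mathcal H^2(Y)\le-\int\chi_i\,\partial_{n_i}\varphi\le\mu(Y^+)+\int_{2Q_i}|\chi-\chi_i|\,.
\]

(3) Apply (2) to the disc of radius $M/4$ around $x_i$ in $\Pi_i$. This gives $\mu(2Q_i)\ge M^2/10$. The cubes $2Q_i$ have bounded overlap.

(4) The flat points in a single cube have $\mu$-measure at most $30M^2$. By Lemma~\ref{lem-flat}(2), it suffices to show that only $o(R^{7/3})$ cubes meeting $\overline V$ violate one of the last two conditions for being good. There are $O(R^2)$ such cubes with $3Q\not\subset V$. Among the others, the number with $\int_{3Q}|\Bb_0'|^2>\eta$ is $O(R^{7/3})$ by \eqref{eq-sharp}. By Lemma~\ref{lem-flat}(1), the sum of these integrals is then $o(R^{7/3})$, and hence so is their number.
\end{proof}

\subsection{Insertion of the walls}

Let $Q_i^r=\{x\in Q_i:\dist(x,\partial Q_i)>r\}$. We first make the field exactly one dimensional in the good cubes. The field $\Bb_0-h\chi_ie_3$ is divergence free, with norm at most $M^{-5}$ in $L^2(Q_i)$. It is therefore the curl of a field $\mathbf u_i$ with $\|\mathbf u_i\|_{L^2(Q_i)}\le CM^{-4}$. Put
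\[
\Bb_1=\Bb_0-\sum_i\curl(\xi_i\mathbf u_i)\,,\qquad\xi_i=\min\big(1,\dist(\cdot,Q_i^c)\big)\,.
\]
Then $\Bb_1=h\chi_ie_3$ in $Q_i^1$, and $\|\Bb_1-\Bb_0\|_{L^2(Q_i)}\le CM^{-4}$. By Lemma~\ref{lem-good}(1) and (3),
\begin{equation}\label{eq-B1}
\sum_i\int_{Q_i}\Big(|\Bb_1-\Bb_0|+|\Bb_1'|^2+|\chi-\chi_i|\Big)\le CM^{-2}R^{7/3}\,.
\end{equation}

Let $\overline\Bb$ be the convolution of $\Bb_1$ with a fixed radial mollifier supported in the unit ball. In $Q_i^2$ we have $\overline\Bb=\bar q'(s_i)e_3$. Here $\bar q$ is smooth, $\bar q(s)=0$ for $s\le-1$, and $\bar q(s)=hs$ for $s\ge1$.

Choose the following cut-off functions, all with values in $[0,1]$.
\begin{itemize}
\item $\zeta_i\in C_c^\infty(Q_i^2)$ equals $1$ on $Q_i^3$ and has uniformly bounded derivatives.
\item $\gamma\in C^\infty(\R)$ equals $1$ for $s\le2b$ and $0$ for $s\ge2b+1$.
\item $\Theta\in C^\infty(\R)$ equals $1$ on $(-\infty,1/4]$ and $0$ on $[3/4,\infty)$.
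\item $\zeta_0=\min\big(1,(\dist(\cdot,\Omega^c)-1)_+\big)$.
\end{itemize}
Put $t_i=e_3\times n_i$, so that $\curl(g(s_i)t_i)=g'(s_i)e_3$ for any function $g$. With $(f_b,q_b)$ from \eqref{eq-trunc}, define
\begin{align*}
f&=\zeta_0\Big(\big(1-\textstyle\sum_i\zeta_i\big)\Theta(\overline B_3/h)+\sum_i\zeta_if_b(s_i)\Big)\,,\\
\ab&=\textstyle\sum_i\zeta_i\,(\gamma q_b)(s_i)\,t_i\,,\\
\Jb&=\overline\Bb+\textstyle\sum_i\curl\Big(\zeta_i\,\big((1-\gamma)q_b-\bar q\big)(s_i)\,t_i\Big)\,.
\end{align*}
The field $\Jb$ is smooth and divergence free. Outside the layers $L_i=\{x\in Q_i:|s_i|\le3b\}$,
\begin{equation}\label{eq-out}
f=\zeta_0\,\Theta(\overline B_3/h)\,,\qquad\ab=0\,,\qquad\Jb=\overline\Bb\,.
\end{equation}
In $Q_i^3$,
\begin{equation}\label{eq-in}
f=f_b(s_i)\,,\qquad f\ab=(f_bq_b)(s_i)\,t_i\,,\qquad\Jb+\curl\ab=q_b'(s_i)e_3\,.
\end{equation}
Moreover, $\Jb=0$ on the convex set $Y_i=Q_i^3\cap\{s_i<2b\}$. Within distance $b$ of a good cube, $\nabla f$, $\ab$, $\curl\ab$ and $\Jb$ are bounded by $C_b$.

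Consider the quadratic form
\[
\mathcal Q(p,\xi)=|p|^2-4h\Imag(\overline{p_1}p_2)+|\xi|^2\,,\qquad p\in\C^3\,,\ \xi\in\R^3\,.
\]
It is positive definite because $2h<1$. If $\psi$ has compact support in $\Omega$, then \eqref{eq-bog} gives
\begin{equation}\label{eq-squares}
\mathcal F(\psi,\Ab)=\int_\Omega\mathcal Q\big(p,\Bb-h(1-\rho)e_3\big)+\int_{\Omega^c}|\Bb-\Bb_*|^2\,.
\end{equation}
Accordingly, we define the energy before quantization by
\[
\mathcal F_0=\int_\Omega\mathcal Q\big(\nabla f-if\ab,\;\Jb+\curl\ab-h(1-f^2)e_3\big)+\int_{\Omega^c}|\Jb-\Bb_*|^2\,.
\]
Let $\Delta$ be the quantity in Lemma~\ref{lem-quant}, for $\Jb$, $Z=\supp f$ and the sets $Y_i$.

\subsection{Energy of the trial configuration}

\begin{lem}\label{lem-cells}
With $\mathcal R=\big(C_bM^{-1/2}+o(1)\big)R^{7/3}$, we have
\[
\mathcal F_0\le\sigma_b\,\mu(\R^3)+\int_V|\Bb_0'|^2+\mathcal R\,,\qquad\Delta\le\mathcal R\,.
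\]
\end{lem}

\begin{proof}
For a cell $c$, put $c^*=21c$. We distinguish five classes of cells. A cell with a mixed face is near $Z$, and a cell near $Z$ is within distance $1$ of $Z$ in the maximum norm.

\medskip
\emph{Exterior cells: $2c^*$ does not meet $\overline\Omega$.} Here $f=0$, and $\Jb=\Bb_*$ by the mean value property. These cells contribute nothing.

\medskip
\emph{Boundary cells: $2c^*$ meets $\overline\Omega\setminus V$.} There are $O(R^2)$ such cells. Each contributes at most $C\big(1+\int_{c^*\cap V}|\Bb_0'|^2\big)$ to $\mathcal F_0$ and to $\Delta$. By Lemma~\ref{lem-flat}(1), the total is $o(R^{7/3})$. All remaining cells satisfy $2c^*\subset V$.

\medskip
\emph{Core cells: for some $i$, $c^*$ meets $L_i$ and $c^*\subset Q_i^{2b}$.} If such a cell is near $Z$, it is contained in $Y_i$. Hence core cells do not contribute to $\Delta$. By \eqref{eq-in}, the integrand of $\mathcal F_0$ on them is $\mathfrak w(f_b,q_b)(s_i)$. This is nonnegative and vanishes for $|s_i|\ge b$. By Lemma~\ref{lem-good}(2), the core cells in $Q_i$ contribute at most
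\[
\sigma_b\,\mathcal H^2(\Pi_i\cap Q_i^b)\le\sigma_b\big(\mu(Q_i)+M^{-10}\big)\,.
\]
The sum over $i$ is at most $\sigma_b\mu(\R^3)+\mathcal R$.

\medskip
\emph{Seam cells: $c^*$ meets some $L_i$, but $c$ is not a core cell.} Such a cell lies within distance $4b$ of $\Pi_i$. Its projection onto $\Pi_i$ lies within distance $7b$ of $\partial Q_i$. By Lemma~\ref{lem-good}(2), the number of seam cells associated with $i$ is at most $8b\big(\mu(\Gamma\cap2Q_i)+M^{-10}\big)$. By \eqref{eq-Gamma}, there are at most $Cb^2M^{-1}R^{7/3}$ seam cells in all. Each contributes at most $C_b$ to $\mathcal F_0$ and to $\Delta$.

\medskip
\emph{Ordinary cells: all the others.} For these, \eqref{eq-out} holds on $c^*$ with $\zeta_0=1$. Put
\[
\df_c^0=\min\Big(\int_{c^*}\chi,\int_{c^*}(1-\chi)\Big)\,,\qquad\df_c=\df_c^0+\int_{c^*}|\Bb_1-\Bb_0|\le C\,.
\]
We claim that
\begin{equation}\label{eq-defect}
\sum_{c\text{ ordinary}}\df_c\le\mathcal R\,.
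\end{equation}
The second terms of $\df_c$ are controlled by \eqref{eq-B1}. So is $\df_c^0$ when $c^*$ lies in a good cube $Q_i$, because $\chi_i$ is then constant on $c^*$. For the remaining ordinary cells, $2c^*$ lies in the union of $\Gamma$ and the bad cubes. By \eqref{eq-Gamma} and Lemma~\ref{lem-good}(4), the sum of $\mu(2c^*)$ over these cells is at most $(CbM^{-1}+o(1))R^{7/3}$. Thus \eqref{eq-defect} follows from the Cauchy-Schwarz inequality once we prove
\begin{equation}\label{eq-poinc}
\df_c^0\le C\mu(2c^*)+C\Big(\mu(2c^*)\int_{2c^*}|\Bb_0'|^2\Big)^{1/2}\,.
\end{equation}

To this end, let $\varphi$ be a smooth probability density with compact support in the base of $2c^*$, bounded below on the base of $c^*$. Put $r(x_3)=\int\chi\varphi\,dx'$, with $x_3$ ranging over the height of $c^*$. The Poincar\'e inequality in each slice and the equation $\Div\Bb_0=0$ give
\[
\int r(1-r)\,dx_3\le C\mu(2c^*)\,,\qquad\int r'^2\,dx_3\le C\int_{2c^*}|\Bb_0'|^2\,.
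\]
If $r\le2/3$ throughout, or $r\ge1/3$ throughout, then $\df_c^0\le C\int r(1-r)$. Otherwise $r$ crosses the interval $[1/3,2/3]$, so that
\[
\frac13\le\int_{\{1/3\le r\le2/3\}}|r'|\le C\Big(\int r(1-r)\Big)^{1/2}\Big(\int r'^2\Big)^{1/2}.
\]
Since $\df_c^0\le C$, this proves \eqref{eq-poinc}, and with it \eqref{eq-defect}.

We can now estimate the contribution of an ordinary cell. Let $\iota\in\{0,1\}$ be the majority value of $\chi$ on $c^*$. On $15c$ we have
\[
|\overline B_3/h-\iota|+|\nabla\overline B_3|\le C\df_c\,.
\]
In particular, there is a constant $c_0>0$ such that $f\equiv1-\iota$ on $15c$ whenever $\df_c<c_0$. It follows that the integrand of $\mathcal F_0$ on $c$ is at most $|\overline\Bb'|^2+C\df_c$. By Jensen's inequality, \eqref{eq-B1} and \eqref{eq-defect}, the ordinary cells contribute at most $\int_V|\Bb_0'|^2+\mathcal R$ to $\mathcal F_0$.

It remains to bound their contribution to $\Delta$. If $c$ has a mixed face, then $f$ vanishes on that face but not on all of $15c$, so $\df_c\ge c_0$. Thus the number of these faces is at most $\mathcal R$. If $c$ is near $Z$, then $\iota=0$ or $\df_c\ge c_0$. In both cases $\int_{c^*}\chi\le C\df_c$. Since $\Bb_0$ vanishes where $\chi=0$, we have $|\Bb_0|\le C\chi+|\Bb_0'|^2$ on $c^*$. Hence
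\[
\|\Jb\|_{L^\infty(c)}+\|\Jb\|_{L^\infty(c)}^2\le C\df_c+C\int_{c^*\cap\{\chi=1\}}|\Bb_0'|^2\,.
\]
The sets $c^*\cap\{\chi=1\}$ that occur here have bounded overlap. Their total volume is $O(R^{7/3})$ by \eqref{eq-defect}. By Lemma~\ref{lem-flat}(1), the last integrals add up to $o(R^{7/3})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-ub}]
Take $v$ and $\Ab_1$ from Lemma~\ref{lem-quant}, and put $\psi=fv$ and $\Ab=\Ab_1+\ab$. Then $|\psi|\le1$, and $\psi$ has compact support in $\Omega$. Since $\curl\Ab-\Hb\in L^2(\R^3)$, a change of gauge makes the pair admissible. We have
\begin{align*}
p&=v(\nabla f-if\ab)+f(\nabla-i\Ab_1)v\,,\\
\Bb-h(1-\rho)e_3&=\big[\Jb+\curl\ab-h(1-f^2)e_3\big]+(\curl\Ab_1-\Jb)-hf^2(1-|v|^2)e_3\,.
\end{align*}
Multiplying the first argument of $\mathcal Q$ by a number of modulus at most one does not increase $\mathcal Q$. The triangle inequality in \eqref{eq-squares} and Lemma~\ref{lem-quant} therefore give
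\[
\mathcal F(\psi,\Ab)^{1/2}\le\mathcal F_0^{1/2}+C\Delta^{1/2}\,.
\]
Insert Lemma~\ref{lem-cells} and \eqref{eq-sharp}. Let $R\to\infty$, then $M\to\infty$, then $b\to\infty$, and finally $\varepsilon\to0$.
\end{proof}

\section{Proof of main theorems}

\subsection{Proof of Theorem~\ref{thm-main}}

By \eqref{eq-split} and Theorem~\ref{thm-ub}, only the lower bound on $\inf\mathcal F$ remains. It suffices to consider pairs with $|\psi|\le1$ and $\mathcal F\le CR^{7/3}$. For these, \eqref{eq-calib} and Theorem~\ref{thm-lb}, with $D=\omega$ and $\alpha=1$, give $\mathcal F\ge(\Lambda(\omega)-o(1))R^{7/3}$. \qed

\subsection{Proof of Theorem~\ref{thm-distr}}

By \eqref{eq-calib}, the two normalized integrals in the statement are bounded. Pass to a subsequence along which they converge, to $\mathsf w$ and $\mathsf k$ respectively. By \eqref{eq-calib} and Theorem~\ref{thm-main}, the sum of the corresponding integrals over all of $\Omega$ has upper limit at most $\Lambda(\omega)$. Apply Theorem~\ref{thm-lb} with $\alpha=1$ to $D$ and to $\omega\setminus\overline D$. Since $|\partial D|=0$, we obtain $\mathsf w+\mathsf k=\Lambda(D)$.

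The same theorem gives $\alpha\mathsf w+\mathsf k\ge\alpha^{2/3}\Lambda(D)$ for all $\alpha>0$, with equality at $\alpha=1$. Differentiating at $\alpha=1$ gives $\mathsf w=\frac23\Lambda(D)$, and hence $\mathsf k=\frac13\Lambda(D)$. These values do not depend on the subsequence. \qed

\subsection{Proof of Theorem~\ref{thm-plate}}

Put $\Bb_*=\theta he_3$. For a pair of finite energy, the flux of $\Bb$ through each horizontal torus is $\theta hL^2$. Hence $\mathcal E=h^2\theta(2-\theta)|\Omega|+\mathcal F$, with $\mathcal F$ as in \eqref{eq-F}. In all estimates, the surface scale $R^2$ is replaced by $L^2$, and the energy scale $R^{7/3}$ by $L^2R^{1/3}$. The error in \eqref{eq-calib} becomes $O(L^2R^{1/6})$. Section~\ref{sec-lb} applies with $T=1$ and with cylinders based at $La$, where $a\in(\R/\Z)^2$.

For the upper bound, use \eqref{eq-box} with the whole plate as a single box. Then $w/w_0\to1$, because $L/R^{2/3}\to\infty$. Dilate the unit lattice and the grid of side $M$ by factors tending to one, so that both become $L$-periodic. The estimates of Section~\ref{sec-ub} are unchanged. We only have to check that the construction in Lemma~\ref{lem-quant} can be made periodic.

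The flux of $\Jb$ through a horizontal torus lies in $2\pi\Z$. The second cohomology of $(\R/L\Z)^2\times\R$, with real or integer coefficients, is determined by this flux. Hence $\dd\alpha=\dd\alpha_0+\dd\nu_0$, where $\alpha_0$ is periodic and $\nu_0$ is a cochain on the lattice in $\R^3$ with values in $2\pi\Z$. After a change of gauge, $\alpha=\alpha_0+\nu_0$. As in Step~1 of that proof, a further periodic change of gauge gives $\alpha_0\in2\pi\Z$ on the edges contained in the sets $Y_i$.

Let $\alpha^1$ equal $\alpha_0$ on active edges and $0$ on the others. The description of $\phi=\dd\alpha^1$ in Step~1 remains valid modulo $2\pi$, which is all that was used. Perform the rounding on the quotient lattice. The resulting cochain $z$ has finite support, so its flux through horizontal tori vanishes. Therefore $z=\dd\nu$ with $\nu$ periodic and $2\pi\Z$-valued. The field $\Ab_1$ again has integrals in $2\pi\Z$ along active edges.

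For a period $k$, we have $\Ab_1(\cdot+k)-\Ab_1=\nabla\vartheta_k$, where $\vartheta_k$ can be chosen with values in $2\pi\Z$ at the vertices. The formula for $v$ then gives $v(\cdot+k)=e^{i\vartheta_k}v$. Thus the trial pair is gauge equivalent to its translates, and the proof is complete. \qed

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

\bibitem{CHMO} S. J. Chapman, S. D. Howison, J. B. McLeod, J. R. Ockendon, Normal/superconducting transitions in Landau-Ginzburg theory. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 119 (1991), 117--124.

\bibitem{CCKO} R. Choksi, S. Conti, R. V. Kohn, F. Otto, Ground state energy scaling laws during the onset and destruction of the intermediate state in a type I superconductor. \emph{Comm. Pure Appl. Math.} 61 (2008), 595--626.

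\bibitem{CKO} R. Choksi, R. V. Kohn, F. Otto, Energy minimization and flux domain structure in the intermediate state of a type-I superconductor. \emph{J. Nonlinear Sci.} 14 (2004), 119--171.

\bibitem{CGOS} S. Conti, M. Goldman, F. Otto, S. Serfaty, A branched transport limit of the Ginzburg-Landau functional. \emph{J. \'Ec. polytech. Math.} 5 (2018), 317--375.

\bibitem{COS} S. Conti, F. Otto, S. Serfaty, Branched microstructures in the Ginzburg-Landau model of type-I superconductors. \emph{SIAM J. Math. Anal.} 48 (2016), 2994--3034.

\bibitem{CGZ} A. Cosenza, M. Goldman, A. Zilio, A $\Gamma$-convergence result for 2D type-I superconductors. arXiv:2504.19587.

\bibitem{FM} I. Fonseca, S. M\"uller, Quasi-convex integrands and lower semicontinuity in $L^1$. \emph{SIAM J. Math. Anal.} 23 (1992), 1081--1098.

\bibitem{FKP} S. Fournais, A. Kachmar, M. Persson, The ground state energy of the three dimensional Ginzburg-Landau functional. Part II: Surface regime. \emph{J. Math. Pures Appl.} 99 (2013), 343--374.

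\bibitem{La} L. D. Landau, On the theory of the intermediate state of superconductors. \emph{J. Phys. USSR} 7 (1943), 99.

\bibitem{LL} L. D. Landau, E. M. Lifshitz, L. P. Pitaevskii, \emph{Electrodynamics of continuous media}, 2nd edition. Pergamon, 1984.

\bibitem{Mo} L. Modica, The gradient theory of phase transitions and the minimal interface criterion. \emph{Arch. Rational Mech. Anal.} 98 (1987), 123--142.

\bibitem{OV} F. Otto, T. Viehmann, Domain branching in uniaxial ferromagnets: asymptotic behavior of the minimum energy. \emph{Calc. Var. Partial Differential Equations} 38 (2010), 135--181.

\bibitem{Sch} A. Schrijver, \emph{Theory of linear and integer programming}. Wiley, 1986.

\end{thebibliography}

\end{document}
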